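\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bz}{\mathbf{z}}

\title[Squarefree numbers beyond the square-root error term]{Squarefree numbers in arithmetic progressions: beyond the square-root error term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the error term in the count of squarefree numbers up to $X$ in a reduced class modulo a prime $q$. We prove that it is $O((X/q)^{1/2-\delta})$ for $X^{\epsilon}\leq q\leq X^{1/2-\epsilon}$, and that it is $O((X/q)^{1/2}+X^{1/4})$ for every prime $q$. These bounds improve, in turn, the two terms of Hooley's estimate of 1975. We also show that smooth double sums of generalized Kloosterman sums cancel as soon as they have $q^{1/2+\epsilon}$ terms. The proofs rest on an incidence bound for translates of a curve, obtained by Lewko's polynomial method.
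\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Squarefree numbers in arithmetic progressions}
The indicator function of the squarefree numbers is $\mu^2$, where $\mu$ is the M\"obius function. For $X\geq q$ and $(a,q)=1$, its distribution modulo $q$ is measured by
$$
E(X,q,a):=\sum_{\substack{n\leq X\\ n\equiv a\ (\mathrm{mod}\ q)}}\mu^2(n)-\frac{1}{\varphi(q)}\sum_{\substack{n\leq X\\ (n,q)=1}}\mu^2(n).
$$
Sharpening work of Prachar \cite{Prachar}, Hooley \cite{Hooley} proved that
\begin{equation}\label{Hooley}
E(X,q,a)\ll (X/q)^{1/2}+q^{1/2+\epsilon}.
\end{equation}
A conjecture going back to Montgomery (see \cite{Croft,NunesConj}) predicts the bound $X^{\epsilon}(X/q)^{1/4}$, so both terms of \eqref{Hooley} should be too large.

Most later work concerns the second term, which limits the exponent of distribution to $2/3$. Nunes raised this exponent to $13/19$ for prime moduli \cite{NunesLarge}, and then to $25/36$ for squarefree moduli \cite{NunesLeast}. The exponent $3/4$ holds for almost all moduli by Liu, Shparlinski and Zhang \cite{LSZ}, and Mangerel \cite{Mangerel} went slightly further for smooth moduli. These results come from upper bounds for the number of integers in the progression that have a large square factor.

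The first term is of a different nature. It arises from the square factors $n^2$ of size about $X/q$, each of which contributes an error of order $1$. To reduce it one has to show that these errors cancel.

Our main result improves both terms for prime moduli.

\begin{thm}\label{main}
Let $q$ be a prime, let $a$ be coprime with $q$, and let $X\geq q$.
\begin{enumerate}
\item[(i)] For every $\epsilon>0$ there is $\delta=\delta(\epsilon)>0$ such that
$$
E(X,q,a)\ll_{\epsilon}(X/q)^{1/2-\delta}\qquad\text{whenever }X^{\epsilon}\leq q\leq X^{1/2-\epsilon}.
$$
\item[(ii)] With an absolute implied constant,
$$
E(X,q,a)\ll (X/q)^{1/2}+X^{1/4}.
$$
\end{enumerate}
\end{thm}

Part (i) reaches the point $q=X^{1/2}$ at which the first term of \eqref{Hooley} stops being dominant. The lower bound on $q$ is natural, since for a fixed modulus such a saving requires a zero-free half-plane for Dirichlet $L$-functions.

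Part (ii) is the estimate that would follow, up to a factor $X^{\epsilon}$, from square-root cancellation in all incomplete exponential sums with phase $c\bar n^2/q$. It gives equidistribution for primes $q=o(X^{3/4})$, and it shows that every reduced class modulo a prime $q$ contains a squarefree number of size $O(q^{4/3})$. Heath-Brown \cite{HB} and Nunes \cite{NunesLeast} had $q^{13/9+\epsilon}$ and $q^{36/25+\epsilon}$.

Theorem \ref{main} falls short of the two main goals of the subject: we obtain neither the exponent of distribution $1$ nor Montgomery's conjecture. We also do not treat composite moduli. A recent preprint \cite{OAI} announces a proof of Vojta's conjecture. If correct, it should give much better bounds for the large square factors and so supersede (ii). Such bounds do not provide the cancellation needed for (i), and we make no use of that preprint.

\subsection{Sums of exponential sums}
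Write $e(x)=e^{2\pi ix}$ and $e_q(x)=e(x/q)$, and let $\bar u$ be the inverse of $u$ modulo $q$. The method of \cite{NunesLarge} relies on the normalized sums
\begin{equation}\label{NunesK}
K(m,n)=q^{-1/2}\sum_{u\in\F_q^{\times}}e_q(am\bar u^2+bnu),\qquad q\nmid ab.
\end{equation}
They are shown there to cancel on average over $m,n\leq q^{\theta}$ when $\theta>4/9$. The general Type I bounds for trace functions of Fouvry, Kowalski, Michel and Sawin \cite{FKMS} require $\theta>1/3$. We reach $\theta>1/4$, for a wider class of sums and for intervals in any position.

Call a pair $\gamma=(f,g)$ of rational functions over $\F_q$ \emph{admissible of degree $d$} if $f=f_1/r$ and $g=g_1/r$, where $f_1,g_1,r\in\F_q[t]$ are linearly independent polynomials of degree at most $d$. Thus $\gamma$ parametrizes a curve that is not a line. Given such a pair and any complex function $w$ on $\F_q$ with $|w|\leq1$, put
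\begin{equation}\label{defK}
K(m,n):=q^{-1/2}\sideset{}{^*}\sum_{u\in\F_q}w(u)\,e_q\big(mf(u)+ng(u)\big),
\end{equation}
where the star excludes the zeros of $r$. The sum \eqref{NunesK} is the case $w=1$, $\gamma=(at^{-2},bt)$, $d=3$.

\begin{thm}\label{smooth}
Let $q$ be a prime and let $K$ be given by \eqref{defK}. Let $\mathcal M$ and $\mathcal N$ be intervals of $M$ and $N$ consecutive integers, with $1\leq M,N\leq q$. Then
$$
\sum_{m\in\mathcal M}\sum_{n\in\mathcal N}K(m,n)\ll_d q^{1/6}(MN)^{2/3}+q^{1/2}(\log q)^2 .
$$
\end{thm}

This saves a power of $q$ over $MN$ once $MN\geq q^{1/2+\epsilon}$. The exponent $1/2$ cannot be lowered in this generality, because $K(0,0)$ has size $q^{1/2}$ when $w=1$. One of the two variables may also carry arbitrary coefficients.

\begin{thm}\label{typeI}
With the same notation, suppose that $MN^2\geq q$ and $M^2N\leq q^2$. Then for all complex numbers $\alpha_m$,
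$$
\sum_{m\in\mathcal M}\sum_{n\in\mathcal N}\alpha_mK(m,n)\ll_d \|\bm\alpha\|_2\,M^{1/2}N\left(\frac{MN^2}{q}\right)^{-1/6}\log q,
$$
where $\|\bm\alpha\|_2^2=\sum_m|\alpha_m|^2$.
\end{thm}

For $M=N=q^{1/2}$ the saving is $q^{-1/12}$, against $q^{-1/32}$ in \cite[Theorem 1.2]{NunesLarge}. More is known for classical Kloosterman sums \cite{KSWX}, where the congruences that arise can be treated with the divisor bound.

The common source of the three theorems is the following estimate. For $A,B\subset\F_q^2$ let
$$
I(A,B):=\#\{(\ba,u)\in A\times\F_q:\ r(u)\neq0,\ \ba+\gamma(u)\in B\}.
$$

\begin{prop}\label{incidence}
Let $\gamma$ be admissible of degree $d$, and suppose that $|A|\leq|B|$. Then
$$
I(A,B)\ll_d (|A||B|)^{2/3}+|B|+\frac{|A||B|}{q}.
$$
\end{prop}

For lines in place of translates of a curve, this is the Szemer\'edi--Trotter theorem over $\F_q$, recently proved by Lewko \cite{Lewko} and independently by Miao and Xie \cite{MiaoXie}. Extensions to curves appear in \cite{QuangHam,Curves}, and we claim no novelty for Proposition \ref{incidence}. We include a proof, which follows Lewko's with the parameter $t$ in the role of his slope variable.

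\section*{Structure of the article}

Section \ref{algebraic} contains the proof of Proposition \ref{incidence}.

In Section \ref{sums} we use it to count the points of a curve modulo $q$ in a union of boxes. This is modelled on Iosevich's derivation of Jarn\'{\i}k's bound from the Szemer\'edi--Trotter theorem \cite{Iosevich}, and Theorems \ref{smooth} and \ref{typeI} follow from it. We then iterate the incidence bound, as Lewko does for the parabola, and deduce cancellation in $\sum_{n\leq N}\mu(n)e_q(c\bar n^2)$ for $N\geq q^{1/2+\epsilon}$. Estimates of this kind, in this range, go back to Bourgain \cite{Bourgain}. The general bound of \cite{FKM} requires $N\geq q^{3/4+\epsilon}$, which would restrict Theorem \ref{main}(i) to $q\leq X^{2/5-\epsilon}$.

In Section \ref{final} we prove Theorem \ref{main}. The point count handles the large square factors, and the M\"obius sum handles those of size close to $X/q$.

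\section{Algebraic considerations}\label{algebraic}

Fix an admissible pair $\gamma=(f,g)$ of degree $d<q$. Since $f$ is non-constant and has degree less than $q$, we have $f'\neq0$. Let $k=\F_q(t)$. We regard polynomials in $x,y,t$ as elements of $k[x,y]$, and we consider the derivation
$$
\partial:=\frac{\partial}{\partial t}+f'(t)\frac{\partial}{\partial x}+g'(t)\frac{\partial}{\partial y}
$$
of this ring. It does not increase the degree in $(x,y)$. By the chain rule,
\begin{equation}\label{chain}
\frac{d}{dt}\,Q(\ba+\gamma(t))=(\partial Q)(\ba+\gamma(t))\qquad(Q\in k[x,y],\ \ba\in\F_q^2).
\end{equation}
For $\bb=(b_1,b_2)\in\F_q^2$, define a homomorphism of $k$-algebras by
$$
\Phi_{\bb}:k[x,y]\longrightarrow k[[z]],\qquad \Phi_{\bb}(Q)=Q\big(\bb+\gamma(t)-\gamma(t-z)\big).
$$
The constant term of $\Phi_{\bb}(Q)$ is $Q(\bb)\in k$. Since $\Phi_{\bb}(x-b_1)=f'(t)z+O(z^2)$, the map $\Phi_{\bb}$ is surjective modulo every power of $z$.

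We use B\'ezout's theorem in the following form: if $Q_1,Q_2\in k[x,y]$ are coprime and have degree at most $D$, then $\dim_k k[x,y]/(Q_1,Q_2)\leq D^2$.

\begin{lem}\label{contact}
Let $Q\in k[x,y]$, $\bb\in\F_q^2$ and $0\leq m\leq q$. If $(\partial^jQ)(\bb)=0$ for all $0\leq j<m$, then $z^m$ divides $\Phi_{\bb}(Q)$.
\end{lem}

\begin{proof}
The derivation $\nabla=\partial/\partial t+\partial/\partial z$ of $k[[z]]$ annihilates $\gamma(t-z)$, so $\nabla\Phi_{\bb}(Q)=\Phi_{\bb}(\partial Q)$. Suppose that $\Phi_{\bb}(Q)=cz^j+O(z^{j+1})$ with $c\neq0$ and $j<m$. Applying $\nabla^j$ and taking constant terms gives $j!\,c=(\partial^jQ)(\bb)=0$. This is impossible because $j<q$.
\end{proof}

The next two lemmas treat the cases where $Q$ is coprime with $\partial Q$ and where it divides $\partial Q$.

\begin{lem}\label{coprime}
Let $Q\in k[x,y]$ have degree at most $D$ and be coprime with $\partial Q$. For each $\bb\in B$, let $0\leq m_{\bb}\leq q$ be an integer such that $(\partial^jQ)(\bb)=0$ for all $0\leq j<m_{\bb}$. Then
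$$
\sum_{\bb\in B}m_{\bb}\leq |B|+D^2.
$$
\end{lem}

\begin{proof}
Suppose that $m_{\bb}\geq2$. The map $\Phi_{\bb}$ induces a surjection from $k[x,y]$ onto $k[z]/(z^{m_{\bb}-1})$. By Lemma \ref{contact}, its kernel contains $Q$ and $\partial Q$. The kernel also contains a power of the maximal ideal of $\bb$, so the kernels attached to distinct points are comaximal. By the Chinese remainder theorem, $k[x,y]/(Q,\partial Q)$ has a quotient of dimension $\sum_{\bb}\max(m_{\bb}-1,0)$. The result follows from B\'ezout's theorem.
\end{proof}

\begin{lem}\label{invariant}
Let $Q\in k[x,y]$ be irreducible of degree at most $D$, where $dD<q$, and suppose that $Q$ divides $\partial Q$. Then $Q(\bb)=0$ for at most one $\bb\in\F_q^2$.
\end{lem}

\begin{proof}
Every $\partial^jQ$ is a multiple of $Q$. Hence, if $Q(\bb)=0$, Lemma \ref{contact} shows that $z^q$ divides $\Phi_{\bb}(Q)$. But $r(t-z)^D\Phi_{\bb}(Q)$ is a polynomial in $z$ of degree at most $dD<q$. Therefore $\Phi_{\bb}(Q)=0$.

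Suppose that also $Q(\bb+\bv)=0$, with $\bv=(v_1,v_2)\in\F_q^2$ non-zero, and put $Q_1(x,y)=Q(x+v_1,y+v_2)$. Then $\Phi_{\bb}(Q_1)=\Phi_{\bb+\bv}(Q)=0$. The image of $\Phi_{\bb}$ has infinite dimension over $k$, so $Q$ and $Q_1$ are not coprime. They are irreducible and have the same form of top degree, so $Q_1=Q$.

It follows that $Q(x+\lambda v_1,y+\lambda v_2)-Q(x,y)$ vanishes for every $\lambda\in\F_q$. Its degree in $\lambda$ is less than $q$, so it vanishes identically. Thus $Q$ is a non-zero polynomial in $v_2x-v_1y$. As $\Phi_{\bb}(Q)=0$, the series $\Phi_{\bb}(v_2x-v_1y)$ is algebraic over $k$, and therefore lies in $k$. This means that $v_2f-v_1g$ is constant, contrary to admissibility.
\end{proof}

\begin{lem}\label{withD}
Let $A$ be non-empty, and let $D$ be a positive integer such that $(2d+4)|A|\leq D^2$ and $dD<q$. Then
$$
I(A,B)\ll_d \frac{|A||B|}{D}+|B|+D^2.
$$
\end{lem}

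\begin{proof}
Put $L=\lfloor(2d+4)|A|/D\rfloor$, so that $L\leq D$. We look for $P\in\F_q[x,y,t]$, of degree at most $D$ in $(x,y)$ and at most $L$ in $t$, such that
$$
P(\ba+\gamma(t))=0\ \text{ in }k\qquad\text{for every }\ba\in A.
$$
The polynomial $r(t)^DP(\ba+\gamma(t))$ has degree at most $dD+L$, so these are at most $(d+2)D|A|$ linear conditions. The number of coefficients of $P$ is
$$
(L+1)\binom{D+2}{2}>(d+2)D|A|.
$$
Hence there is a non-zero solution $P$.

Let $P_1,\dots,P_s$ be the distinct irreducible factors of $P$ that involve $x$ or $y$. By Gauss's lemma they remain irreducible and pairwise non-associate in $k[x,y]$. We can partition $A$ into sets $A_1,\dots,A_s$ in such a way that $P_i(\ba+\gamma(t))=0$ for all $\ba\in A_i$.

\textbf{The factors with $P_i\mid\partial P_i$.} If $\ba\in A_i$ and $\ba+\gamma(u)=\bb$, then $u$ is a root of $P_i(\bb)\in\F_q[t]$. By Lemma \ref{invariant} this polynomial is non-zero for all but at most one $\bb$. The exceptional point contributes at most $d|A_i|$, since $\gamma$ takes each value at most $d$ times. Therefore $I(A_i,B)\leq|B|\deg_tP_i+d|A_i|$. Together these factors contribute at most $L|B|+d|A|$.

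\textbf{The remaining factors.} Let $Q$ be their product and let $A'$ be the union of the corresponding sets $A_i$. For each such factor, $\partial Q\equiv(Q/P_i)\,\partial P_i\not\equiv0$ modulo $P_i$. So $Q$ and $\partial Q$ are coprime.

Put $Q_j=r^{2j}\partial^jQ$. Then $Q_{j+1}=r^2\partial Q_j-2jrr'Q_j$, and by induction $Q_j\in\F_q[x,y,t]$ with $\deg_tQ_j\leq L+2dj$. By \eqref{chain} we have $Q_j(\ba+\gamma(t))=0$ for all $j\geq0$ and $\ba\in A'$.

For $\bb\in B$, let $\nu_{\bb}$ be the number of $u\in\F_q$ with $r(u)\neq0$ and $\bb-\gamma(u)\in A'$. Each such $u$ is a root of $Q_j(\bb)$. Hence $(\partial^jQ)(\bb)=0$ whenever $L+2dj<\nu_{\bb}$. Let $m_{\bb}$ be the number of integers $j\geq0$ satisfying this inequality. Then $m_{\bb}\leq q$ and $\nu_{\bb}\leq L+2dm_{\bb}$, and Lemma \ref{coprime} gives
$$
I(A',B)=\sum_{\bb\in B}\nu_{\bb}\leq L|B|+2d(|B|+D^2).
$$
We conclude by adding the two contributions and recalling that $|A|\leq D^2$.
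\end{proof}

\begin{proof}[Proof of Proposition \ref{incidence}]
The trivial bound $I(A,B)\leq q|B|$ suffices when $q\leq2d$. We may therefore assume that $q>2d$ and that $A$ is non-empty. Let $D=\min(D_1,D_2)$, where
$$
D_1=\big\lceil(2d+4)(|A||B|)^{1/3}\big\rceil,\qquad D_2=\lfloor(q-1)/d\rfloor .
$$
If $D^2\geq(2d+4)|A|$, then Lemma \ref{withD} gives the result. Otherwise $D=D_2$, because $|A|\leq|B|$. In that case $|A|\gg_dq^2$, and the trivial bound suffices again.
\end{proof}

\section{Bounds for exponential sums}\label{sums}

From now on the implied constants may depend on $d$.

\subsection{Points of a curve in boxes}
A \emph{box of format $H_1\times H_2$} is the image in $\F_q^2$ of a product of two intervals containing at most $H_1$ and $H_2$ integers respectively.

\begin{lem}\label{boxes}
Let $\gamma$ be admissible of degree $d$, and let $H_1,H_2\leq q$ be positive integers. If $\mathcal R$ is a union of $R$ boxes of format $H_1\times H_2$, then
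$$
\#\{u\in\F_q:\ r(u)\neq0,\ \gamma(u)\in\mathcal R\}\ll R^{2/3}(H_1H_2)^{1/3}+R+\frac{RH_1H_2}{q}.
$$
\end{lem}

\begin{proof}
Let $T$ be the left-hand side, which we may assume is positive. Take
$$
A=\{0,\dots,H_1-1\}\times\{0,\dots,H_2-1\},\qquad B=A+\mathcal R.
$$
Then $H_1H_2=|A|\leq|B|\leq4R|A|$ and $I(A,B)\geq|A|T$. Now apply Proposition \ref{incidence}.
\end{proof}

\subsection{Proof of Theorems \ref{smooth} and \ref{typeI}}
For $x,y\in\F_q$ put
$$
F(x)=\sum_{m\in\mathcal M}\alpha_me_q(mx),\qquad G(y)=\sum_{n\in\mathcal N}e_q(ny),
$$
with $\alpha_m=1$ in the case of Theorem \ref{smooth}. In both theorems the sum $\Sigma$ to be estimated satisfies
\begin{equation}\label{opened}
|\Sigma|\leq q^{-1/2}\sideset{}{^*}\sum_{u\in\F_q}|F(f(u))|\,|G(g(u))|.
\end{equation}

\begin{proof}[Proof of Theorem \ref{smooth}]
Let $|x|\leq q/2$ be the least absolute value of a representative of $x\in\F_q$. If $i\geq0$ is the least integer with $|x|\leq2^iq/M$, then $i\ll\log q$ and $F(x)\ll2^{-i}M$. Define $j$ in the same way from $y$ and $N$. The points $(x,y)$ with given $(i,j)$ lie in one box of format $H_1\times H_2$, where $H_1,H_2\leq q$ and $H_1H_2\ll2^{i+j}q^2/(MN)$. By \eqref{opened} and Lemma \ref{boxes},
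$$
\Sigma\ll\frac{MN}{q^{1/2}}\sum_{i,j\ll\log q}2^{-i-j}\left(\Big(\frac{2^{i+j}q^2}{MN}\Big)^{1/3}+\frac{2^{i+j}q}{MN}\right).
$$
Summing over $i$ and $j$ gives the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{typeI}]
Partition $\{0,\dots,q-1\}$ into the intervals
$$
\mathcal I_i=[iq/M,(i+1)q/M)\cap\Z\qquad(0\leq i<M),
$$
and likewise into $N$ intervals $\mathcal J_j$. Let $F_i$ and $G_j$ be the maxima of $|F|$ on $\mathcal I_i$ and of $|G|$ on $\mathcal J_j$. Summing geometric series gives $\sum_jG_j\ll N\log q$.

Choose $x_i\in\mathcal I_i$ with $|F(x_i)|=F_i$. The points $x_i/q$ can be split into three families, each $1/M$-spaced modulo $1$. For such a family the large sieve inequality \cite[Theorem 7.7]{IK} bounds $\sum|F(x_i)|^2$ by $2M\|\bm\alpha\|_2^2$. Hence $\sum_iF_i^2\ll M\|\bm\alpha\|_2^2$.

Fix $j$, and let $T_i$ be the number of $u$ with $\gamma(u)\in\mathcal I_i\times\mathcal J_j$. Put $V=q^2/(MN)$. Apply Lemma \ref{boxes} to the $R$ boxes for which $T_i$ is largest. It shows that the $R$-th largest of the $T_i$ is $\ll(V/R)^{1/3}+1+V/q$. Consequently
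$$
\sum_iT_i^2\ll V^{2/3}M^{1/3}+M+\frac{MV^2}{q^2}\ll V^{2/3}M^{1/3},
$$
where the last step uses $M^2N\leq q^2$ and $MN^2\geq q$. By the Cauchy--Schwarz inequality, $\sum_iT_iF_i\ll V^{1/3}M^{2/3}\|\bm\alpha\|_2$, uniformly in $j$. Now \eqref{opened} gives
$$
\Sigma\ll q^{-1/2}N(\log q)\,V^{1/3}M^{2/3}\|\bm\alpha\|_2=\|\bm\alpha\|_2\,q^{1/6}M^{1/3}N^{2/3}\log q,
$$
which is the stated bound.
\end{proof}

\subsection{Sums twisted by the M\"obius function}
In the rest of the paper, a star on a sum over integers restricts every variable to be coprime with $q$. Completion and the Weil bound give
\begin{equation}\label{Weil}
\sideset{}{^*}\sum_{n\leq Y}e_q(c\bar n^2)\ll Yq^{-1/2}+q^{1/2}\log q\qquad(q\nmid c,\ Y>0).
\end{equation}
Our aim is the following estimate.

\begin{prop}\label{Mobius}
Let $0<\epsilon<1/2$. There is $\delta_0=\delta_0(\epsilon)>0$ such that, for $q^{1/2+\epsilon}\leq N\leq q^{1/\epsilon}$, $Y\leq N$ and $q\nmid c$,
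$$
\Big|\sideset{}{^*}\sum_{n\leq Y}e_q(c\bar n^2)\Big|+\Big|\sideset{}{^*}\sum_{n\leq Y}\mu(n)e_q(c\bar n^2)\Big|\ll_{\epsilon}Nq^{-\delta_0}.
$$
\end{prop}

We first show that sums of boundedly many inverse squares do not concentrate. Fix $0<\eta\leq1$. Choose an integer $s\geq1$ with $3(2/3)^s\leq\eta$, and put $\ell=2^s-1$.

\begin{lem}\label{flat}
Let $\mathcal U$ be the set of integers coprime with $q$ in an interval of $U\leq q$ consecutive integers. Then for every $\lambda\in\F_q$,
$$
R_{\mathcal U}(\lambda):=\#\{(u_1,\dots,u_\ell)\in\mathcal U^\ell:\ \bar u_1^2+\dots+\bar u_\ell^2=\lambda\}\ll_\eta U^\ell\Big(U^{-2+\eta}+\frac1q\Big).
$$
\end{lem}

\begin{proof}
We may assume that $\mathcal U$ is non-empty. Take $\gamma=(t,t^{-2})$. Let $\sigma$ be the function on $\F_q^2$ that equals $1/U$ on $\gamma(\mathcal U)$ and vanishes elsewhere. Let $\sigma_i$ be its $(2^i-1)$-fold convolution, and put $\rho_i=\max\sigma_i$. Each $\sigma_i$ has total mass at most $1$, and
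$$
\sigma_{i+1}(\bz)\leq\frac1U\sum_{\ba\in\F_q^2}\ \sum_{u\in\F_q^\times}\sigma_i(\ba)\,\sigma_i\big(\bz-\ba-\gamma(u)\big).
$$
The double sum has the form $\sum_{\ba,u}\phi_1(\ba)\phi_2(\ba+\gamma(u))$, where $\phi_1$ and $\phi_2$ take values in $[0,\rho_i]$ and have mass at most $1$.

For fixed $\phi_2$ this is a linear form in $\phi_1$ with non-negative coefficients. It does not decrease if we replace $\phi_1$ by $\rho_i\mathbf 1_A$, where $A$ consists of the $\min(q^2,\lceil1/\rho_i\rceil)$ points with the largest coefficients. We may then replace $\phi_2$ by $\rho_i\mathbf 1_B$ in the same way. Since $|A|=|B|\leq2/\rho_i$, Proposition \ref{incidence} gives
$$
\rho_{i+1}\ll\frac1U\Big(\rho_i^{2/3}+\frac1q\Big).
$$
We have $\rho_1=1/U$ and $U^{-1}(qU)^{-2/3}\leq U^{-3}+(qU)^{-1}$. By induction,
$$
\rho_i\ll_i U^{-3+3(2/3)^i}+\frac1{qU}.
$$
On the support of $\sigma_s$ the first coordinate takes at most $\ell U$ values. Hence $R_{\mathcal U}(\lambda)\leq U^\ell\cdot\ell U\rho_s$, and the lemma follows.
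\end{proof}

\begin{lem}\label{typeII}
Let $U,V\geq1$ and $q\nmid c$, and suppose that $|\alpha_u|,|\beta_v|\leq1$. Then
$$
\sideset{}{^*}\sum_{u\leq U,\ v\leq V}\alpha_u\beta_ve_q(c\bar u^2\bar v^2)\ll_\eta UV\Big(\frac{q}{(UV)^{2-\eta}}+\frac1U+\frac1V+\frac1q\Big)^{1/(2\ell^2)}.
$$
\end{lem}

\begin{proof}
We may assume that $U$ and $V$ are integers. Put $\varrho(U)=U^{-2+\eta}+q^{-1}$. First suppose that $U,V\leq q$, and let $S$ be the sum with $u$ and $v$ running over any two sets $\mathcal U$ and $\mathcal V$ as in Lemma \ref{flat}.

We apply H\"older's inequality in both variables, following Karatsuba. For suitable numbers $\theta_v$ of modulus $1$,
\begin{align*}
|S|^\ell&\leq V^{\ell-1}\sum_{v\in\mathcal V}\theta_v\Big(\sum_{u\in\mathcal U}\alpha_ue_q(c\bar u^2\bar v^2)\Big)^{\ell}\\
&\leq V^{\ell-1}\sum_{\lambda\in\F_q}R_{\mathcal U}(\lambda)\Big|\sum_{v\in\mathcal V}\theta_ve_q(c\lambda\bar v^2)\Big|.
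\end{align*}
Since $\sum_\lambda R_{\mathcal U}(\lambda)\leq U^\ell$, a second application gives
$$
|S|^{\ell^2}\leq(UV)^{\ell(\ell-1)}\Big|\sum_{\lambda,\lambda'\in\F_q}\xi(\lambda)\xi'(\lambda')e_q(c\lambda\lambda')\Big|,
$$
with $|\xi|\leq R_{\mathcal U}$ and $|\xi'|\leq R_{\mathcal V}$. By Cauchy--Schwarz and Parseval, the last double sum is at most $q^{1/2}\|\xi\|_2\|\xi'\|_2$ in modulus. Lemma \ref{flat} gives $\|\xi\|_2^2\ll U^{2\ell}\varrho(U)$ and $\|\xi'\|_2^2\ll V^{2\ell}\varrho(V)$. Therefore
\begin{equation}\label{bilinear}
S\ll UV\big(q\varrho(U)\varrho(V)\big)^{1/(2\ell^2)}.
\end{equation}

If $U>q$, we cover the range of $u$ by $O(U/q)$ intervals of length $q$ and note that $\varrho(q)\asymp\varrho(U)$. We treat $V$ in the same way. So \eqref{bilinear} holds for all $U$ and $V$. Expanding $q\varrho(U)\varrho(V)$ and using $\eta\leq1$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Mobius}]
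The first sum is $\ll Nq^{-\epsilon}\log q$ by \eqref{Weil}. For the second, put $W=q^{\epsilon/4}$ and write $\mu=\mu_{\leq}+\mu_{>}$, where $\mu_{\leq}$ is the restriction of $\mu$ to $[1,W]$. Vaughan's identity reads
$$
\mu=2\mu_{\leq}-\mu_{\leq}*\mu_{\leq}*1+\mu_{>}*\mu_{>}*1 .
$$
The first term contributes $O(W)$. By \eqref{Weil}, the second contributes
$$
\ll W^2Nq^{-\epsilon}\log q=Nq^{-\epsilon/2}\log q.
$$
The third contributes
$$
\sideset{}{^*}\sum_{\substack{u,v>W\\ uv\leq Y}}\mu(u)\beta_v\,e_q(c\bar u^2\bar v^2),
$$
where $\beta=\mu_{>}*1$. By the divisor bound, $|\beta_v|\leq q^{o(1)}$ for $v\leq q^{1/\epsilon}$.

Split this sum into $O_\epsilon((\log q)^2)$ ranges $U<u\leq2U$, $V<v\leq2V$, with $U,V\geq W$ and $UV\leq N$. The ranges with $UV\leq Nq^{-\epsilon/2}$ contribute at most $Nq^{-\epsilon/2+o(1)}$.

In the other ranges $UV\geq q^{(1+\epsilon)/2}$. For $V<v\leq2V$ we write
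$$
\mathbf 1_{uv\leq Y}=\int_0^1e(\theta v)\sum_{V<v'\leq\min(2V,Y/u)}e(-\theta v')\,d\theta .
$$
The inner sum is $\ll\min(V,\|\theta\|^{-1})$ uniformly in $u$, where $\|\theta\|$ is the distance to the nearest integer. So the condition $uv\leq Y$ can be removed at the cost of a factor $O_\epsilon(\log q)$.

Now apply Lemma \ref{typeII} with $\eta=\epsilon/2$. Since $(1+\epsilon)(1-\epsilon/4)\geq1+\epsilon/2$, we have $q(UV)^{-2+\eta}\leq q^{-\epsilon/2}$. Each range therefore contributes at most $Nq^{-\epsilon/(8\ell^2)+o(1)}$. The proposition follows with $\delta_0=\epsilon/(9\ell^2)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{final}

For $Y>0$ and $b$ coprime with $q$, put
$$
\Delta(Y,b):=\sum_{\substack{m\leq Y\\ m\equiv b\ (\mathrm{mod}\ q)}}1-\frac1{q-1}\sideset{}{^*}\sum_{m\leq Y}1 .
$$
The first sum equals $\lfloor(Y-b)/q\rfloor-\lfloor-b/q\rfloor$ and the second equals $\lfloor Y\rfloor-\lfloor Y/q\rfloor$. With $\psi(x)=x-\lfloor x\rfloor-1/2$, this gives
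\begin{equation}\label{psi}
\Delta(Y,b)=\psi\Big(\frac{-b}{q}\Big)-\psi\Big(\frac{Y-b}{q}\Big)+O\Big(\frac1q\Big).
\end{equation}
In particular $\Delta(Y,b)\ll1$. The identity $\mu^2(l)=\sum_{n^2\mid l}\mu(n)$ gives
\begin{equation}\label{decomp}
E(X,q,a)=\sideset{}{^*}\sum_{n\geq1}\mu(n)\,\Delta(X/n^2,a\bar n^2),
\end{equation}
where the terms with $n>X^{1/2}$ vanish.

\subsection{Large square factors}

\begin{lem}\label{tail}
For every $N_1\geq1$,
$$
\sideset{}{^*}\sum_{n>N_1}\big|\Delta(X/n^2,a\bar n^2)\big|\ll\frac{X}{qN_1}+\Big(\frac X{N_1}\Big)^{1/3}.
$$
\end{lem}

\begin{proof}
Let $N=2^iN_1\leq X^{1/2}$ with $i\geq0$, and put $M=X/N^2$. The range $N<n\leq2N$ contributes at most $T+O(MN/q)$, where $T$ is the number of solutions of
$$
mn^2\equiv a\pmod q,\qquad 1\leq m\leq M,\quad 1\leq n\leq2N.
$$
Each $n$ allows at most one class of $m$ modulo $q$, and each $m$ allows at most two classes of $n$. So $T\ll MN/q$ if $M\geq q$ or $2N\geq q$. Otherwise Lemma \ref{boxes}, with $\gamma=(at^{-2},t)$ and $R=1$, gives $T\ll(MN)^{1/3}+MN/q$. Since $MN=X/N$, the lemma follows on summing over $i$.
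\end{proof}

We can now prove part (ii). Take $N_1=\max\big((X/q)^{1/2},X^{1/4}\big)$. In \eqref{decomp}, the terms with $n\leq N_1$ contribute $O(N_1)$, and by Lemma \ref{tail} so do the others.

\subsection{Square factors of size close to $X/q$}
We turn to part (i). We may assume that $\epsilon\leq1/4$, since otherwise the range is empty. Let $\delta_0<1$ be the constant of Proposition \ref{Mobius}, and put
$$
J=X/q,\qquad Z=q^{\delta_0/6},\qquad N_0=J^{1/2}/Z,\qquad N_1=J^{1/2}Z,\qquad H=\lfloor Z^2\rfloor .
$$
Then $1\leq H\leq Z^2<q$. The hypothesis $X^{\epsilon}\leq q\leq X^{1/2-\epsilon}$ implies that
$$
J\geq q^{1+2\epsilon}\qquad\text{and}\qquad q^{1/2+\epsilon}\leq N_1\leq X^{1/2}\leq q^{1/\epsilon}.
$$

The terms of \eqref{decomp} with $n\leq N_0$ contribute $O(J^{1/2}/Z)$. By Lemma \ref{tail} and the inequality $q\leq J$, those with $n>N_1$ contribute
$$
\ll\frac{J^{1/2}}{Z}+\Big(\frac{qJ^{1/2}}{Z}\Big)^{1/3}\ll J^{1/2}Z^{-1/3}.
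$$
In the remaining terms we insert \eqref{psi}. Its error term contributes $O(N_1/q)$, which is $O(J^{1/2}/Z)$. We obtain
\begin{equation}\label{reduced}
E(X,q,a)=\Psi_0-\Psi_1+O(J^{1/2}Z^{-1/3}),
\end{equation}
where, for $\kappa\in\{0,1\}$,
$$
\Psi_\kappa:=\sideset{}{^*}\sum_{N_0<n\leq N_1}\mu(n)\,\psi\Big(\frac{\kappa J}{n^2}-\frac{a\bar n^2}{q}\Big).
$$

By Vaaler's theorem \cite{Vaaler}, there are coefficients $c_h\ll1/|h|$ and $d_h\ll1/H$ such that, for all real $x$,
$$
\Big|\psi(x)-\sum_{0<|h|\leq H}c_he(hx)\Big|\leq\sum_{|h|\leq H}d_he(hx).
$$
It follows that
$$
\Psi_\kappa\ll\frac{N_1}{H}+\sum_{0<|h|\leq H}\frac1{|h|}\big(|S_h(\mu)|+|S_h(1)|\big),
$$
where
$$
S_h(\omega):=\sideset{}{^*}\sum_{N_0<n\leq N_1}\omega(n)\,e\Big(\frac{h\kappa J}{n^2}\Big)e_q(-ha\bar n^2).
$$
For $0<|h|\leq H$ we have $q\nmid ha$. The function $y\mapsto e(h\kappa J/y^2)$ has total variation at most $2\pi|h|Z^2$ on $[N_0,\infty)$. Partial summation and Proposition \ref{Mobius}, with $N=N_1$, give
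$$
|S_h(\mu)|+|S_h(1)|\ll_\epsilon|h|Z^2N_1q^{-\delta_0}.
$$
Therefore
$$
\Psi_\kappa\ll_\epsilon\frac{N_1}{H}+HZ^2N_1q^{-\delta_0}\ll J^{1/2}\big(Z^{-1}+Z^5q^{-\delta_0}\big)\ll J^{1/2}Z^{-1}.
$$
Inserting this in \eqref{reduced}, we find that
$$
E(X,q,a)\ll_\epsilon (X/q)^{1/2}q^{-\delta_0/18}.
$$
Since $q\geq X^\epsilon\geq(X/q)^\epsilon$, part (i) holds with $\delta=\epsilon\delta_0/18$. This completes the proof of Theorem \ref{main}. \qed

\begin{rmk}
When $q\geq X^{1/2}$, the critical values of $n$ are $O(q^{1/2})$. To carry this proof of (i) any further, one would need a power saving in $\sum_{n\leq N}e_q(c\bar n^2)$ for $N=q^{1/2}$ and every $c$ coprime with $q$. The bound \eqref{Weil} is trivial there, and we know no substitute for it.
\end{rmk}

\end{document}
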